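\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}

\title{Total curvature of nodal sets of elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that nodal sets of second-order elliptic equations have locally finite total curvature in every dimension. For H\"older coefficients and doubling index $N$, the $L^1$ norm of the second fundamental form is at most $C^{N^2}$. Consequently, the nodal set of a Laplace eigenfunction on any smooth closed manifold has integrable mean curvature and no generalized boundary. For smooth coefficients we also obtain the optimal quadratic dependence on the vanishing order at small scales. The exponent one cannot be improved: in dimension at least three, every stronger integrability condition fails for some eigenfunction on a smooth torus.
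\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$, and let $u\in C^2(B_2)$ be a real solution of
\begin{equation}\label{eq:pde}
a_{ij}\partial_{ij}u+b_i\partial_iu+Vu=0\qquad\text{in }B_2\subset\R^n.
\end{equation}
The matrix $a$ is symmetric, and for some $\kappa,\alpha\in(0,1)$,
\begin{equation}\label{eq:coeff}
a\ge\kappa I,\qquad \|a\|_{C^{0,\alpha}}+\|b\|_{C^{0,\alpha}}+\|V\|_{C^{0,\alpha}}\le\kappa^{-1}.
\end{equation}
We say that $u$ has doubling index at most $N$, where $N\ge1$, if
\begin{equation}\label{eq:doubling}
0<\sup_{B_{2r}(x)}|u|\le2^N\sup_{B_r(x)}|u|\qquad(x\in B_1,\ 0<r\le1/2).
\end{equation}
When $a$ is Lipschitz, every nonzero solution satisfies such an inequality locally \cite{GL}. Write
\[
Z=\{u=0\},\qquad S=\{u=0,\ \nabla u=0\},\qquad Z^*=Z\setminus S.
\]
The second fundamental form $\II$ of the hypersurface $Z^*$ is, up to sign, the restriction of $D^2u/|\nabla u|$ to its tangent space. The \emph{total curvature} of the nodal set in a Borel set $E$ is
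\[
\mu(E)=\mu_u(E)=\int_{Z^*\cap E}|\II|\,d\HH^{n-1}.
\]
The curvature can be unbounded near $S$, and $\mu$ scales like the $(n-2)$-dimensional measure of $S$. The problem we settle is the following: \textit{is the total curvature of a nodal set locally finite, with a bound depending only on the doubling index, when the coefficients are not analytic?}

We first recall what is known about the size of $Z$ and $S$. Donnelly and Fefferman \cite{DF} found the order of the nodal volume of eigenfunctions for analytic metrics. In the smooth case, Hardt and Simon \cite{HS} proved an exponential upper bound and Logunov \cite{Log} a polynomial one. A recent preprint \cite{OA} gives smooth metrics for which the analytic upper bound fails. Han \cite{Han} proved that $S$ is countably $(n-2)$-rectifiable. Local finiteness of $\HH^{n-2}(S)$ for smooth coefficients is due to Han, Hardt and Lin \cite{HHL}, and critical sets were treated in \cite{HHHN}. After the work of Cheeger, Naber and Valtorta \cite{CNV}, Naber and Valtorta \cite{NV} bounded the volume of the $r$-neighborhood of the effective singular set by $C^{N^2}r^2$ for Lipschitz coefficients. Huang and Jiang \cite{HJ} obtained volume estimates for H\"older coefficients under a doubling assumption.

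Less is known about curvature. For analytic coefficients, local finiteness of $\mu$ follows from subanalytic geometry, and Lin and Liu \cite{LL} bounded the Betti numbers of level sets. In the plane, finiteness for smooth coefficients follows from the local description of nodal lines \cite{Cheng}, and Bourgain and Rudnick \cite{BR} studied total curvature on the flat two-torus. For smooth coefficients and $n\ge3$, the best information we know of comes from combining \cite{NV} with the area bound, which gives
\[
\HH^{n-1}\bigl(\{x\in Z^*\cap B_{1/2}:|\II(x)|>t\}\bigr)\le C/t.
\]
This yields $\II\in L^p$ for $p<1$ and leaves a logarithmic divergence at $p=1$. Our first theorem removes it.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:pde}--\eqref{eq:doubling}. There is $C=C(n,\kappa,\alpha)$ such that
\[
\int_{Z^*\cap B_r(x)}|\II|\,d\HH^{n-1}\le C^{N^2}r^{n-2}\qquad\text{whenever }B_r(x)\subset B_1.
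\]
\end{theorem}

\begin{theorem}\label{thm:eigen}
Let $(\mathcal M,g)$ be a smooth closed connected Riemannian $n$-manifold, and let $\varphi\not\equiv0$ satisfy $\Delta_g\varphi+\lambda\varphi=0$ with $\lambda>0$. Then
\begin{equation}\label{eq:eigen}
\int_{Z^*}|\II|\,d\HH^{n-1}\le Ce^{C\lambda},\qquad C=C(\mathcal M,g).
\end{equation}
Moreover, if $\vec H$ is the mean curvature vector of $Z^*$, then every $C^1$ vector field $X$ on $\mathcal M$ satisfies
\begin{equation}\label{eq:variation}
\int_{Z^*}\operatorname{div}_{Z^*}X\,d\HH^{n-1}=-\int_{Z^*}\langle\vec H,X\rangle\,d\HH^{n-1}.
\end{equation}
\end{theorem}

\begin{remark}
The field $X$ need not vanish on $S$. Thus the nodal set is an integral varifold of bounded first variation, and its first variation has no singular part.
\end{remark}

Theorem~\ref{thm:main} is proved by induction on the degree of an approximating harmonic polynomial. This scheme, and the cone-splitting argument within it, come from the study of critical sets \cite{NV,LS,HJ}. By itself it gives a bounded contribution to $\mu$ from each dyadic scale, which is not summable. The additional step is a pointwise estimate: approximate homogeneity about $n-1$ independent centers forces $\II$ to be small, and the errors can be summed over all scales. Summation over neck regions is also how Jiang and Naber \cite{JN} reach an endpoint curvature bound for manifolds with bounded Ricci curvature.

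We do not claim that the growth $C^{N^2}$ is optimal. For smooth coefficients we find the right order in small balls, whose radius depends on the solution.

\begin{theorem}\label{thm:quadratic}
Suppose the coefficients are smooth and $u$ vanishes to finite order $m\ge1$ at $p$. There is $r_p>0$ such that
\[
\mu(B_r(p))\le C(n)\,m^2r^{n-2}\qquad(0<r\le r_p).
\]
For $n\ge3$ the order $m^2$ is attained by harmonic polynomials.
\end{theorem}

Here we slice by two-planes on which the leading polynomial has an isolated complex critical point. This is the method of \cite{HHL,HHHN} for singular and critical sets. Chen and Wang \cite{CW} carry it out near an arbitrary homogeneous harmonic polynomial, with the constant $C(n)(m-1)^2$.

The last theorem shows that $L^1$ is the exact endpoint, and that finite total curvature is compatible with infinite topology.

\begin{theorem}\label{thm:sharp}
Let $n\ge3$, and let $\Theta:[0,\infty)\to[0,\infty)$ be nondecreasing with $\Theta(t)/t\to\infty$ as $t\to\infty$. There are smooth metrics on $\mathbb T^n$, arbitrarily $C^\infty$-close to the flat one, with an eigenfunction for which
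\[
\int_{Z^*}\Theta(|\II|)\,d\HH^{n-1}=\infty\qquad\text{and}\qquad\dim H_1(Z;\mathbb Q)=\infty.
\]
\end{theorem}

\begin{remark}
Theorem~\ref{thm:main} fails if the coefficients are only continuous; see Proposition~\ref{prop:continuous}.
\end{remark}

\part*{Part I. Finiteness of the Total Curvature}

Section~\ref{sec:prelim} describes how the harmonic expansion of a solution changes with the scale. Section~\ref{sec:stable} contains the main estimate, and Section~\ref{sec:global} deduces Theorems~\ref{thm:main} and~\ref{thm:eigen}. Section~\ref{sec:smooth}, which is independent of these, gives the upper bound in Theorem~\ref{thm:quadratic}.

\section{Preliminaries}\label{sec:prelim}

Fix an integer $M\ge1$, which will bound all degrees. The letter $C$ denotes constants depending on $n$ and $\alpha$, and $K$ denotes constants of the form $C^M$. Both may change from line to line. A parameter is \emph{small} if it is at most a suitable $K^{-1}$. Constants depend on a parameter only after it has been fixed at a value of the form $K^{-1}$. We use freely that, for polynomials of degree at most $M$, the largest coefficient and the norms in $L^2(B_{1/4})$ and $C^3(B_{20})$ are comparable up to a factor $K$. A \emph{dyadic} number is one of $1,\frac12,\frac14,\dots$.

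A \emph{$\delta$-solution} is a $C^2$ solution of the equation \eqref{eq:pde} in $B_{10}$ with
\[
\|a-I\|_{C^{0,\alpha}}+\|b\|_{C^{0,\alpha}}+\|V\|_{C^{0,\alpha}}\le\delta.
\]
We always take $\delta$ small. This class is preserved by rotations, by scalar multiples, and by $u\mapsto u(x+r\,\cdot)$ when $B_{10r}(x)\subset B_{10}$. For $x\in B_5$ and dyadic $r$, put
\[
u_{x,r}(y)=u(x+rA_xy),\qquad A_x=a(x)^{1/2}=I+O(\delta).
\]
On $B_1$ this function solves an equation whose coefficients differ from those of $\Delta$ by at most $C\delta r^\alpha$ in $C^{0,\alpha}$.

Let $\|\cdot\|$ be the norm of $L^2(B_1)$, and let $\Pi_k$ be the orthogonal projection onto the homogeneous harmonic polynomials of degree $k$. These spaces are mutually orthogonal, and their closed span consists of all harmonic functions in $L^2(B_1)$. Set $\Pi_{\le m}=\sum_{k\le m}\Pi_k$.

\begin{lemma}\label{lem:step}
Let $u$ be a $\delta$-solution and $v=u_{x,r}$. For every harmonic polynomial $Q$ of degree at most $M$,
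\begin{equation}\label{eq:schauder}
\|v-Q\|_{C^2(B_{7/8})}\le C\|v-Q\|+K\delta r^\alpha\|Q\|.
\end{equation}
Furthermore,
\begin{equation}\label{eq:step}
\Bigl\|u_{x,r/2}-\sum_{k\ge0}2^{-k}\Pi_kv\Bigr\|\le C\delta r^\alpha\|v\|.
\end{equation}
\end{lemma}

\begin{proof}
The rescaled operator applied to $v-Q$ has $C^{0,\alpha}$ norm at most $K\delta r^\alpha\|Q\|$. So \eqref{eq:schauder} is the interior Schauder estimate.

Let $d(y)=1-|y|$. The equation and the interior estimate on $B_{d(y)/2}(y)$ give
\[
d(y)^4|\Delta v(y)|^2\le C(\delta r^\alpha)^2\,d(y)^{-n}\int_{B_{d(y)/2}(y)}v^2.
\]
By Fubini's theorem, $\|d^2\Delta v\|\le C\delta r^\alpha\|v\|$. For $\psi\in C_c^\infty(B_1)$, Hardy's inequality gives $\|d^{-2}\psi\|\le C\|D^2\psi\|=C\|\Delta\psi\|$. Therefore
\[
|\langle v,\Delta\psi\rangle|\le C\delta r^\alpha\|v\|\,\|\Delta\psi\|.
\]
By Weyl's lemma, the functions $\Delta\psi$ are dense in the orthogonal complement of the harmonic functions. Hence $\|v-\sum_k\Pi_kv\|\le C\delta r^\alpha\|v\|$. Since $u_{x,r/2}=v(\cdot/2)$, this proves \eqref{eq:step}.
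\end{proof}

In place of a frequency function we use the ratios
\[
q_m(x,r)=\frac{\|u_{x,r}-\Pi_{\le m}u_{x,r}\|}{\|\Pi_{\le m}u_{x,r}\|},\qquad0\le m\le M,
\]
with the value $\infty$ when the denominator vanishes.

\begin{lemma}\label{lem:heredity}
There is a dyadic $\tau\in[K^{-1},\frac12]$ such that $q_m(x,r)\le1$ implies:
\begin{enumerate}
\item[(i)] $q_m(x,2^{-j}r)\le\min\{1,\,2^{-j}+K\delta\}$ for all $j\ge0$;
\item[(ii)] $q_m(x',\tau r)\le1$ for all $x'\in B_{\tau r}(x)\cap B_5$;
\item[(iii)] $u(x)\ne0$, if $m=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L=\|\Pi_{\le m}u_{x,r}\|>0$, so that $\|u_{x,r}\|\le2L$. By \eqref{eq:step},
\begin{align*}
\|\Pi_{\le m}u_{x,r/2}\|&\ge(2^{-m}-C\delta r^\alpha)L,\\
\|u_{x,r/2}-\Pi_{\le m}u_{x,r/2}\|&\le\bigl(2^{-m-1}q_m(x,r)+C\delta r^\alpha\bigr)L.
\end{align*}
Thus $q_m(x,r/2)\le\frac12q_m(x,r)+K\delta\le\frac23$, and iteration gives (i). If $m=0$, iterating the first inequality shows that the averages of $u_{x,2^{-j}r}$ stay away from zero. This is (iii).

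For $|x'-x|<\tau r$ with $\tau$ small, \eqref{eq:schauder} with $Q=0$ gives
\[
\|u_{x',r/2}-u_{x,r/2}\|\le C(\tau+\delta)\|u_{x,r}\|\le K(\tau+\delta)\|u_{x,r/2}\|.
\]
Hence $q_m(x',r/2)\le1$, and (ii) follows from (i) at $x'$.
\end{proof}

Define
\[
F_m=\sup\bigl\{\mu_u(B_1):u\text{ is a $\delta$-solution and }q_m(\cdot,1)\le1\text{ on }B_1\bigr\}.
\]
By (iii), $F_0=0$. By (ii) and scaling,
\begin{equation}\label{eq:ball}
x\in B_4,\quad q_m(x,r)\le1\quad\Longrightarrow\quad\mu(B_{\tau r}(x))\le F_mr^{n-2}.
\end{equation}
Covering by such balls, we obtain for Borel sets $E\subset B_4$ that
\begin{equation}\label{eq:set}
\operatorname{diam}E\le Kr,\quad q_m(\cdot,r)\le1\text{ on }E\quad\Longrightarrow\quad\mu(E)\le KF_mr^{n-2}.
\end{equation}

\section{Curvature estimates near homogeneous harmonic polynomials}\label{sec:stable}

Throughout this section $P$ is a homogeneous harmonic polynomial of degree $m\le M$, and $u$ is a $\delta$-solution, with
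\begin{equation}\label{eq:close}
\|P\|=1,\qquad\sup_{B_{10}}|u-P|\le\eps,\qquad\delta\le\eps,
\end{equation}
where $\eps$ is small. Until Proposition~\ref{prop:general} we assume $m\ge2$.

\subsection{The stopping radius}

For $x\in B_4$ set $v_j=2^{mj}u_{x,2^{-j}}$ and
\[
l_j=\|\Pi_{\le m-1}v_j\|,\qquad P_j=\Pi_mv_j,\qquad h_j=\|v_j-\Pi_{\le m}v_j\|.
\]
This is the usual splitting into growing, neutral and decaying modes; compare \cite{Si2}. For any $\delta$-solution, \eqref{eq:step} gives
\begin{equation}\label{eq:modes}
l_{j+1}\ge2l_j-e_j,\qquad\|P_{j+1}-P_j\|\le e_j,\qquad h_{j+1}\le\tfrac12h_j+e_j,
\end{equation}
where $e_j=K\delta2^{-j\alpha}\|v_j\|$. Also $\|v_{j+1}\|\le K\|v_j\|$.

Let $J$ be the first index $j\ge0$ with $l_j\ge2$, and put $r_x=2^{-J}$. If there is no such index, put $J=\infty$ and $r_x=0$. Each $l_j$ is continuous in $x$, so $r_x$ is upper semicontinuous.

\begin{lemma}\label{lem:neck}
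Let $x\in B_4$ and let $\rho\ge r_x$ be dyadic. There is a homogeneous polynomial $Q$ of degree $m$ such that
\begin{align}
\|\rho^{-m}u(x+\rho\,\cdot)-P\|_{C^2(B_{3/4})}&\le K(\eps+r_x/\rho),\label{eq:fixed}\\
\|\rho^{-m}u(x+\rho\,\cdot)-Q\|_{C^2(B_{3/4})}&\le K(\rho^\alpha+r_x/\rho).\label{eq:decay}
\end{align}
If $r_x>0$, then $q_{m-1}(x,r_x)\le1$. If $r_x=0$, then $x\in S$.
\end{lemma}

\begin{proof}
We have $\|v_0-P(x+\cdot)\|\le K\eps$, and $P(x+\cdot)-P$ is harmonic of degree less than $m$. Thus $h_0+\|P_0-P\|\le K\eps$ and $\|v_0\|\le K$. As long as $\|v_i\|\le4$ for all $i<j$, summation of \eqref{eq:modes} gives
\begin{equation}\label{eq:forward}
\|P_j-P\|\le K\eps,\qquad h_j\le K\eps2^{-j\alpha}.
\end{equation}
For $j<J$ these bounds imply $\|v_j\|\le4$. By induction, \eqref{eq:forward} holds for all finite $j\le J$.

Write $\rho=2^{-j}$. Reading the first inequality of \eqref{eq:modes} backwards gives
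\[
l_j\le2\cdot2^{j-i}+K\delta\rho^\alpha\qquad(j\le i<J).
\]
Take $i=J-1$, or let $i\to\infty$ if $J=\infty$. We get $l_j\le K(r_x/\rho+\delta\rho^\alpha)$. This also holds for $j=J$, since $\|v_J\|\le K$. Therefore
\[
\|v_j-P_j\|\le K(\eps\rho^\alpha+r_x/\rho).
\]
Now \eqref{eq:schauder} and \eqref{eq:forward} give \eqref{eq:fixed} and \eqref{eq:decay}, with $Q=P_j\circ A_x^{-1}$.

If $J<\infty$, then $q_{m-1}(x,r_x)\le(\|P_J\|+h_J)/2\le1$. If $J=\infty$, then \eqref{eq:fixed} holds at all scales, so $u$ vanishes at $x$ to order at least $m\ge2$.
\end{proof}

\begin{lemma}\label{lem:split}
For all $x,x'\in B_4$,
\begin{align}
r_{x'}&\le K(r_x+|x-x'|),\label{eq:slow}\\
\|(x'-x)\cdot\nabla P\|&\le K(\eps|x-x'|+r_x+r_{x'}).\label{eq:split}
\end{align}
\end{lemma}

\begin{proof}
Suppose $\rho=r_{x'}>0$ and $r_x+|x-x'|\le t\rho$ with $t$ small. By \eqref{eq:fixed} at $x$,
\[
\|(\rho/2)^{-m}u_{x',\rho/2}-P\|\le K(\eps+t).
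\]
Hence $q_{m-1}(x',\rho/2)>1$. This contradicts Lemmas~\ref{lem:neck} and~\ref{lem:heredity}(i), and proves \eqref{eq:slow}.

For \eqref{eq:split}, note that $\xi\cdot\nabla P$ is the part of degree $m-1$ of $P(\cdot+\xi)-P$. So
\begin{equation}\label{eq:translate}
\|\xi\cdot\nabla P\|\le K\sup_{B_{1/2}}|P(\cdot+\xi)-P|.
\end{equation}
With \eqref{eq:close} and \eqref{eq:fixed} at $\rho=1$, this gives $\|x\cdot\nabla P\|\le K(\eps+r_x)$, and likewise for $x'$. This settles the case $|x-x'|\ge\frac14$. The case $|x-x'|\le r_x+r_{x'}$ is trivial.

Otherwise choose a dyadic $\rho$ with $4|x-x'|\le\rho<8|x-x'|$, and let $\xi=(x'-x)/\rho$. Comparing \eqref{eq:fixed} at $x$ and at $x'$, we bound the right side of \eqref{eq:translate} by $K(\eps+(r_x+r_{x'})/\rho)$. Multiplying by $\rho$ finishes the proof.
\end{proof}

Put $E_\rho=\{x\in B_1:r_x=\rho\}$. Lemma~\ref{lem:neck} shows that
\begin{equation}\label{eq:decomp}
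\mu(B_1)=\sum_{\rho\text{ dyadic}}\mu(E_\rho),\qquad q_{m-1}(\cdot,\rho)\le1\text{ on }E_\rho.
\end{equation}

\subsection{Polynomials of two variables}

This is the case in which counting balls gives a divergent sum.

\begin{proposition}\label{prop:cylinder}
There is $\eps_1\ge K^{-1}$ such that, if \eqref{eq:close} holds with $\eps=\eps_1$ and $P=c_0\operatorname{Re}(x_1+ix_2)^m$, then $\mu(B_1)\le K(1+F_{m-1})$.
\end{proposition}

\begin{proof}
Write $x=(w,z)\in\R^2\times\R^{n-2}$. If $n=2$, the second factor is a point of measure one. We have $|c_0|\ge K^{-1}$ and $\|(w,z)\cdot\nabla P\|\ge K^{-1}|w|$. For small $\eps_1$, Lemma~\ref{lem:split} therefore provides $K_0\in[1,K]$ with
\begin{equation}\label{eq:graph}
|w-w'|\le|z-z'|+K_0(r_x+r_{x'}),\qquad r_{x'}\le K_0(r_x+|x-x'|)
\end{equation}
for $x,x'\in B_4$.

\textbf{Step 1: a summable family of errors.}
Define the upper semicontinuous function
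\[
s(z)=\inf_{|w|<1}r_{(w,z)},\qquad|z|<2.
\]
For each dyadic $\rho$, tile $\R^{n-2}$ by cubes $I$ of side
\[
\ell=\frac{\rho}{K_0(20n^2+1)}.
\]
Let $E_I=\{(w,z)\in E_\rho:z\in I\}$, and let $\mathcal I_\rho$ be the family of cubes with $E_I\ne\emptyset$. These cubes lie in $\{|z|<2\}$. For $I\in\mathcal I_\rho$, \eqref{eq:graph} gives $\operatorname{diam}E_I\le K\rho$ and $s\le K\rho$ on $I$. By \eqref{eq:set},
\begin{equation}\label{eq:crude}
\mu(E_I)\le KF_{m-1}\rho^{n-2}.
\end{equation}
Set
\[
\beta_I=\rho^\alpha+\frac1{|I|}\int_I\frac{s(z)}\rho\,dz.
\]
Summing two geometric series for each $z$, we find
\begin{equation}\label{eq:sum}
\sum_\rho\sum_{I\in\mathcal I_\rho}\beta_I\rho^{n-2}\le K\int_{|z|<2}\Bigl(\sum_\rho\rho^\alpha+\sum_{\rho\ge s(z)/K}\frac{s(z)}\rho\Bigr)dz\le K.
\end{equation}
We will find $\theta\ge K^{-1}$ such that
\begin{equation}\label{eq:fine}
\beta_I\le\theta\quad\Longrightarrow\quad\mu(E_I)\le K\beta_I\rho^{n-2}.
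\end{equation}
Using \eqref{eq:crude} when $\beta_I>\theta$, we then have $\mu(E_I)\le K(1+F_{m-1})\beta_I\rho^{n-2}$ for every cube. The proposition follows from \eqref{eq:decomp} and \eqref{eq:sum}.

\textbf{Step 2: choose $n-1$ centers.}
Suppose that $\beta=\beta_I\le\theta$ with $\theta$ small. In particular $\rho\le\theta$. Take subcubes of $I$ of side $c(n)\ell$ at one vertex and at its $n-2$ neighboring vertices. Each contains a point where $s\le C\beta\rho$. We thus obtain points $p_i=(w_i,z_i)$, $0\le i\le n-2$, with $|w_i|<1$, $z_i\in I$ and
\begin{equation}\label{eq:centers}
r_{p_i}\le C\beta\rho,\qquad\Bigl|\sum_{i\ge1}t_i(z_i-z_0)\Bigr|\ge\tfrac12\ell|t'|
\end{equation}
for all $t'=(t_1,\dots,t_{n-2})$. For small $\theta$ we have $2K_0r_{p_i}\le\ell$. Then \eqref{eq:graph} gives $|p_i-p_0|\le3n\ell$.

Fix $x=(w,z)\in E_I\cap Z$. Since $r_x=\rho$, the two inequalities in \eqref{eq:graph} give
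\[
20n^2\ell\le|x-p_0|\le K\rho.
\]
As $|z-z_0|\le\sqrt n\,\ell$, it follows that $|w-w_0|\ge\frac12|x-p_0|$. Since $\rho$ is small, there is a dyadic $R$ with $4|x-p_0|\le R<8|x-p_0|$. Then $K^{-1}\rho\le R\le K\rho$ and $R\ge r_{p_i}$, and the vectors
\[
X_i=(x-p_i)/R
\]
have length at most $\frac12$.

These vectors are quantitatively independent. Indeed, let $\sigma=\sum_{i\ge0}t_i$ and
\[
W=R\sum_{i\ge0}t_iX_i=\sigma(x-p_0)-\sum_{i\ge1}t_i(p_i-p_0).
\]
The $z$-component and the $w$-component of $W$ give, respectively,
\[
|W|\ge\tfrac12\ell|t'|-\sqrt n\,\ell|\sigma|,\qquad|W|\ge10n^2\ell|\sigma|-3n^{3/2}\ell|t'|.
\]
Adding $8n^{3/2}$ times the first inequality to the second yields $C|W|\ge\ell(|t'|+|\sigma|)$. Hence
\begin{equation}\label{eq:independent}
\Bigl|\sum_{i=0}^{n-2}t_iX_i\Bigr|\ge K^{-1}|t|\qquad(t\in\R^{n-1}).
\end{equation}

\textbf{Step 3: the gradient and the area.}
Since $|w-w_0|\ge R/16$, we have $|\nabla P(X_0)|\ge|c_0|m16^{1-m}\ge K^{-1}$. Apply \eqref{eq:fixed} at $p_0$ and scale $R$. For small $\eps_1$ and $\theta$,
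\begin{equation}\label{eq:gradient}
|\nabla u(x)|\ge K^{-1}R^{m-1},\qquad\sup_{B_{R/2}(x)}|D^2u|\le KR^{m-2}.
\end{equation}
So $Z\cap B_{\rho/K}(x)$ lies in a $1$-Lipschitz graph. This holds at each point of $E_I\cap Z$, a set of diameter at most $K\rho$. Therefore
\begin{equation}\label{eq:area}
\HH^{n-1}(E_I\cap Z)\le K\rho^{n-1}.
\end{equation}

\textbf{Step 4: the second fundamental form.}
Put $\mathsf G=R^{1-m}\nabla u(x)$ and $\mathsf H=R^{2-m}D^2u(x)$. For every $i$, the function $R^{-m}u(p_i+R\,\cdot)$ has value $0$, gradient $\mathsf G$ and Hessian $\mathsf H$ at $X_i$. By \eqref{eq:decay} and \eqref{eq:centers}, it is within $K\beta$ in $C^2(B_{3/4})$ of a homogeneous polynomial $Q$ of degree $m$. Euler's identities
\[
y\cdot\nabla Q=mQ,\qquad(D^2Q)\,y=(m-1)\nabla Q
\]
then give
\[
|X_i\cdot\mathsf G|\le K\beta,\qquad|\mathsf HX_i-(m-1)\mathsf G|\le K\beta.
\]
Let $X_i^\top$ be the projection of $X_i$ onto $T_xZ=\mathsf G^\perp$. By \eqref{eq:gradient}, $|\mathsf G|\ge K^{-1}$ and $|\mathsf H|\le K$. Thus $|X_i-X_i^\top|\le K\beta$, and
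\[
|\langle\mathsf HX_i^\top,T\rangle|\le K\beta\qquad\text{for every unit }T\in T_xZ.
\]
For small $\theta$, the $n-1$ vectors $X_i^\top$ still satisfy \eqref{eq:independent}, with a larger $K$. Every unit vector of $T_xZ$ is therefore a combination of them with coefficients at most $K$. We conclude that
\[
|\II(x)|\le\frac{K\beta}{R|\mathsf G|}\le\frac{K\beta}\rho.
\]
Together with \eqref{eq:area}, this proves \eqref{eq:fine}.
\end{proof}

\subsection{General polynomials}

\begin{proposition}\label{prop:general}
There is $\eps_0\ge K^{-1}$ such that, if $1\le m\le M$ and \eqref{eq:close} holds with $\eps=\eps_0$, then $\mu(B_1)\le K(1+F_{m-1})$.
\end{proposition}

\begin{proof}
If $m=1$, the Schauder estimate gives $\|u-P\|_{C^2(B_5)}\le C\eps_0$. Then $Z\cap B_1$ lies in a graph of bounded slope and curvature, and $\mu(B_1)\le C$.

Let $m\ge2$. Rotate so that
\[
\|\xi\cdot\nabla P\|^2=\sum_i\sigma_i^2\xi_i^2,\qquad\sigma_1\ge\dots\ge\sigma_n\ge0.
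\]
The small number $\eta$ is fixed in the first case below.

\textbf{Case 1: $n=2$ or $\sigma_3\le\eta$.}
With $\zeta=x_1+ix_2$, write
\[
P^0=P(x_1,x_2,0)=\sum_{k=0}^mc_k\zeta^k\bar\zeta^{m-k}.
\]
Since $\|\partial_iP\|\le\eta$ for $i\ge3$, we have $\|P-P^0\|\le K\eta$, and hence $\|\Delta P^0\|\le K\eta$. The identity
\[
\Delta P^0=4\sum_kk(m-k)c_k\zeta^{k-1}\bar\zeta^{m-k-1}
\]
gives $|c_k|\le K\eta$ for $0<k<m$. After a rotation of the $\zeta$-plane, $P$ is therefore within $K\eta$ on $B_{10}$ of a multiple of $\operatorname{Re}\zeta^m$ of norm one. Fix $\eta\ge K^{-1}$ so that this error is at most $\eps_1/2$, and require $\eps_0\le\eps_1/2$. Proposition~\ref{prop:cylinder} applies.

\textbf{Case 2: $n\ge3$ and $\sigma_3>\eta$.}
Write $x=(w,z)\in\R^3\times\R^{n-3}$, so that $\|(w,z)\cdot\nabla P\|\ge\eta|w|$. For small $\eps_0$, \eqref{eq:split} gives
\[
|w-w'|\le|z-z'|+K\rho\qquad(x,x'\in E_\rho).
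\]
Thus the part of $E_\rho$ above a cube of side $\rho$ in $\R^{n-3}$ has diameter at most $K\rho$. At most $C\rho^{3-n}$ such cubes are needed. By \eqref{eq:set}, $\mu(E_\rho)\le KF_{m-1}\rho$, and we sum over $\rho$ using \eqref{eq:decomp}.
\end{proof}

\section{Induction on the degree and the global estimates}\label{sec:global}

\subsection{The local bound}

\begin{lemma}\label{lem:induction}
One can fix $\delta\ge K^{-1}$ so that $F_m\le K(1+F_{m-1})$ for $1\le m\le M$. Consequently $F_M\le C^{M^2}$.
\end{lemma}

\begin{proof}
Let $t=2^{-k}\le\frac18$ be small, and take $\delta\le t/K$. Let $u$ be admissible in the definition of $F_m$, and fix $x\in B_1$. If $q_{m-1}(x,t^2)\le1$, then \eqref{eq:ball} gives $\mu(B_{\tau t^2}(x))\le F_{m-1}$.

Otherwise, Lemma~\ref{lem:heredity}(i) gives $q_{m-1}(x,2^{-j})>1$ and $q_m(x,2^{-j})\le2t$ for $k\le j\le2k$. In the notation of \eqref{eq:modes},
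\[
l_j\le\|P_j\|+h_j,\qquad h_j\le2t(l_j+\|P_j\|).
\]
Hence $l_j\le2\|P_j\|$ and $0<\|v_j\|\le4\|P_j\|$. By \eqref{eq:modes}, the ratios $\gamma_j=l_j/\|P_j\|$ satisfy $\gamma_j\le\frac12\gamma_{j+1}+K\delta$ for $k\le j<2k$. So $\gamma_k\le2t+K\delta$, and
\[
\|v_k-P_k\|\le Kt\|P_k\|.
\]
By \eqref{eq:schauder}, the $\delta$-solution
\[
y\longmapsto\|P_k\|^{-1}(t/16)^{-m}u(x+ty/16)
\]
is within $Kt$ of $P_k/\|P_k\|$ on $B_{10}$. Fix $t\ge K^{-1}$ so that this error is at most $\eps_0$, and then fix $\delta$. Proposition~\ref{prop:general} gives $\mu(B_{t/16}(x))\le K(1+F_{m-1})$.

In both cases the ball has radius at least $K^{-1}$, so $K$ such balls cover $B_1$. The last assertion follows because $F_0=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Constants may now depend on $\kappa$ too. For $x_0\in B_1$ and small $s$, let $\tilde u(y)=u(x_0+s\,a(x_0)^{1/2}y)$. A bounded number of applications of \eqref{eq:doubling}, together with the interior estimate, give
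\[
0<\|\tilde u_{0,1}\|\le2^{C_1N}\|\tilde u_{0,1/2}\|,\qquad C_1=C_1(n,\kappa,\alpha).
\]
Take $M=\lceil C_1N\rceil+1$ and $\delta$ as in Lemma~\ref{lem:induction}. Then $\tilde u$ is a $\delta$-solution for $s\le s_0=C^{-1}\delta^{1/\alpha}$, and $s_0\ge K^{-1}$. By \eqref{eq:step},
\[
\|\tilde u_{0,1/2}-\Pi_{\le M}\tilde u_{0,1/2}\|\le(2^{-M-1}+C\delta)\|\tilde u_{0,1}\|\le\tfrac12\|\tilde u_{0,1/2}\|.
\]
Hence $q_M(0,\frac12)\le1$ for $\tilde u$, and \eqref{eq:ball} gives $\mu_{\tilde u}(B_{\tau/2})\le F_M$.

The linear map $a(x_0)^{1/2}$ changes area and $|\II|$ by bounded factors. Therefore
\[
\mu_u(B_{\tau s/C}(x_0))\le CF_Ms^{n-2}\qquad(x_0\in B_1,\ s\le s_0).
\]
Given $B_r(x)\subset B_1$, take $s=s_0r$ and cover $B_r(x)$ by $K$ of these balls. The resulting constant $KF_M$ is at most $C^{N^2}$.
\end{proof}

\subsection{Eigenfunctions and the first variation}

\begin{proof}[Proof of Theorem~\ref{thm:eigen}]
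\textbf{Step 1: the curvature bound.}
Cover $\mathcal M$ by $C\lambda^{n/2}$ coordinate balls of radius $c\lambda^{-1/2}$. After rescaling, $\varphi$ satisfies \eqref{eq:pde} and \eqref{eq:coeff} with constants depending only on $(\mathcal M,g)$. By the doubling estimate of \cite{DF}, \eqref{eq:doubling} holds with $N\le C\sqrt\lambda$. In the coordinate charts, $|\II_g|\le C(|\II_{\rm Eucl}|+1)$, and $\HH^{n-1}(Z)\le C\lambda^C$ by \cite{Log}. Summing the bounds of Theorem~\ref{thm:main} gives \eqref{eq:eigen}.

\textbf{Step 2: the defect is a measure on $S$.}
Constants may now depend on $\varphi$. We use three known facts.
\begin{enumerate}
\item[(a)] $\HH^{n-1}(Z\cap B_r(p))\le Cr^{n-1}$ for all $p$ and $r$ \cite{HS}.
\item[(b)] $\HH^{n-2}(S)<\infty$ \cite{HHL}.
\item[(c)] $S$ is countably $(n-2)$-rectifiable, and at $\HH^{n-2}$-almost every point of $S$ the leading Taylor polynomial of $\varphi$ is a harmonic polynomial of two variables \cite{Han}.
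\end{enumerate}
By Step 1, the functional
\[
\mathcal T(X)=\int_{Z^*}\bigl(\operatorname{div}_{Z^*}X+\langle\vec H,X\rangle\bigr)\,d\HH^{n-1}
\]
is well defined. It vanishes on Lipschitz fields supported away from $S$.

Cover the compact set $S\cap\operatorname{supp}X$ by finitely many balls of arbitrarily small radii $r_i$, with
\[
\sum_ir_i^{n-2}\le C\HH^{n-2}(S\cap\operatorname{supp}X)+o(1).
\]
Let $\chi$ be the maximum of cutoffs equal to one on these balls and supported in their doubles. Then $\mathcal T(X)=\mathcal T(\chi X)$. By (a), $\int_{Z^*}|\nabla^{Z^*}\chi|\le C\sum r_i^{n-2}$. The terms without a derivative of $\chi$ tend to zero by dominated convergence. Hence
\[
|\mathcal T(X)|\le C\|X\|_\infty\HH^{n-2}(S\cap\operatorname{supp}X).
\]
It follows that $\mathcal T(X)=\int_S\langle\omega,X\rangle\,d\HH^{n-2}$ for a bounded Borel vector field $\omega$.

\textbf{Step 3: the defect vanishes.}
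The measure $\mu$ is finite and $\mu(S)=0$. By the upper density theorem \cite[\S3]{Si1}, $r^{2-n}\mu(B_r(p))\to0$ for $\HH^{n-2}$-almost every $p\in S$. Fix such a point at which, in addition, (c) holds, $S$ has an approximate tangent plane, and $\omega$ has a Lebesgue point.

Use normal coordinates at $p$. The zero set of the leading polynomial is a finite union of hyperplanes through a common $(n-2)$-plane. Away from that plane, $Z/r$ converges to this union locally smoothly with multiplicity one. By (a), the area of $Z/r$ within distance $t$ of the plane is $O(t)$ on bounded sets, uniformly in $r$. A union of hyperplanes has zero first variation. So for $X\in C_c^1(\R^n;\R^n)$,
\[
\int_{T_pS}\langle\omega(p),X\rangle\,d\HH^{n-2}=\lim_{r\to0}r^{2-n}\mathcal T(X(\cdot/r))=0.
\]
Thus $\omega(p)=0$, which proves \eqref{eq:variation}.
\end{proof}

\section{The quadratic bound for smooth coefficients}\label{sec:smooth}

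Let $u$ be as in Theorem~\ref{thm:quadratic}, with $p=0$. If $m=1$, then $\mu(B_r)=O(r^{n-1})$, so assume $m\ge2$. The leading Taylor polynomial $P$ satisfies $a_{ij}(0)\partial_{ij}P=0$. Call a two-plane $\Sigma$ through $0$ \emph{good} if $P|_\Sigma$ is a product of $m$ pairwise nonproportional complex linear forms.

\begin{lemma}\label{lem:good}
Almost every two-plane is good.
\end{lemma}

\begin{proof}
After a linear change of variables, $P$ is harmonic. It has no nonconstant nonnegative factor $G$ \cite{BC}. Indeed, $P=GQ$ with $\deg Q<m$ would give $0=\int_{\partial B_1}PQ=\int_{\partial B_1}GQ^2$.

A nonreal irreducible factor times its conjugate, or the square of a real factor, would be such a $G$. So $P$ is square-free over $\mathbb C$. If $P(e)\ne0$, the discriminant of $t\mapsto P(te+\xi)$ is therefore a nonzero polynomial in $\xi$. Where it does not vanish, $e$ and $\xi$ span a good plane.
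\end{proof}

\begin{lemma}\label{lem:slices}
Let $\Sigma$ be good, and write $x=(y,z)\in\Sigma\times\Sigma^\perp$. For all sufficiently small $r$ and all $|z|<r$, the curve
\[
\Gamma_z=\{y:|y|<r,\ u(y,z)=0,\ \nabla_yu(y,z)\ne0\}
\]
has total curvature at most $Cm^2$, with $C$ absolute.
\end{lemma}

\begin{proof}
Let $\mathfrak m$ be the maximal ideal in the ring of smooth germs at $0\in\R^2$, and let $\mathcal J(f)=(\partial_1f,\partial_2f)$. We use two theorems of Mather; see \cite[Chapter 8]{PS} and \cite{Mar}.
\begin{enumerate}
\item[(D)] If $\mathfrak m^{k+1}\subset\mathfrak m^2\mathcal J(f)$, then $f$ is its Taylor polynomial of degree $k$ composed with a local diffeomorphism tangent to the identity.
\item[(V)] If $e_1,\dots,e_L$ span the quotient by $\mathcal J(f_0)$, then every smooth family $f_z$ through $f_0$ has, near the origin, the form $(f_0+\sum t_i(z)e_i)\circ\phi_z$. Here $t_i$ and $\phi_z$ depend smoothly on $z$, $t_i(0)=0$ and $\phi_0=\mathrm{id}$.
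\end{enumerate}

Let $f=u(\cdot,0)$. The two partial derivatives of $P|_\Sigma$ are coprime forms of degree $m-1$. Their Sylvester matrix is invertible, so the ideal they generate contains all forms of degree $2m-3$; see also \cite[Section 2]{CW}. Thus $\mathfrak m^{2m-3}\subset\mathcal J(f)+\mathfrak m^{2m-2}$. Nakayama's lemma gives $\mathfrak m^{2m-3}\subset\mathcal J(f)$. The same holds for the Taylor polynomial of $f$ of degree $d=2m-2$.

Apply (D) with $k=d$, and then (V) with the monomials of degree at most $2m-4$. Near the origin we obtain
\[
u(y,z)=G_z(\phi_z(y)),\qquad\phi_0(0)=0,\quad D\phi_0(0)=I,
\]
where each $G_z$ is a nonzero polynomial of degree at most $d$.

Let $G$ be the square-free part of $G_z$. For all but finitely many directions $e$, the polynomials $G$ and $\partial_eG$ are coprime. By B\'ezout's theorem, at most $d(d-1)$ regular points of $\{G=0\}$ have tangent direction $e$. Integrating in $e$ bounds the total curvature of the regular part by $\pi d(d-1)$. By Crofton's formula, its length in any disk of radius $2r$ is at most $Cdr$.

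For small $r$ we have $|D\phi_z-I|\le\frac12$ and $|D^2\phi_z|\le C_u$ on $\{|y|<r\}$. So $\Gamma_z$ has total curvature at most $C(d^2+C_udr)$. It remains to take $r\le1/C_u$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:quadratic}]
For a unit vector $\nu$, let $\nu_\Sigma$ be its projection onto $\Sigma$. When $\nu_\Sigma\ne0$, let $T_\Sigma$ be a unit vector spanning $\Sigma\cap\nu^\perp$.

Take $\nu$ to be the normal of $Z^*$. The curvature of $\Gamma_z$ is $|\II(T_\Sigma,T_\Sigma)|/|\nu_\Sigma|$, and the projection $Z^*\to\Sigma^\perp$ has Jacobian $|\nu_\Sigma|$. For good $\Sigma$ and small $r$, the coarea formula and Lemma~\ref{lem:slices} give
\begin{equation}\label{eq:oneplane}
\int_{Z^*\cap B_r\cap\{\nu_\Sigma\ne0\}}|\II(T_\Sigma,T_\Sigma)|\,d\HH^{n-1}\le C(n)m^2r^{n-2}.
\end{equation}

Consider the compact space of pairs $(\nu,\mathsf B)$, where $\nu$ is a unit vector and $\mathsf B$ is a symmetric form on $\nu^\perp$ of Hilbert--Schmidt norm one. For each pair there is a plane $\Sigma$ with $\nu_\Sigma\ne0$ and $|\mathsf B(T_\Sigma,T_\Sigma)|>1/n$: take the span of $\nu$ and a suitable eigenvector of $\mathsf B$. These conditions are open in $(\nu,\mathsf B)$. So a finite family of planes, depending only on $n$, serves all pairs.

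Every rotation of this family has the same property. By Lemma~\ref{lem:good}, some rotation consists of good planes only. Summing \eqref{eq:oneplane} over it proves the bound.
\end{proof}

\part*{Part II. Sharpness}

We now test three features of the estimates: the integrability exponent, the dependence on the vanishing order, and the regularity of the coefficients.

\section{An eigenfunction with no higher integrability}

The construction uses a Liouville torus, as do the examples with infinitely many level components in \cite{BLS,BCH}. Its local model is a flat perturbation of two crossing planes, of the kind used for critical sets in \cite{HHHN}.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
\textbf{\textit{The metric.}}
Use coordinates $(x,y,z,\xi)$ on $(\R/2\pi\mathbb Z)^n$, with $\xi\in\mathbb T^{n-3}$. For $j\ge1$ let $I_j=(2^{-j-1},2^{-j})$. Choose $\chi_j\in C_c^\infty(I_j)$ with values in $[0,1]$, equal to one on the middle third of $I_j$. If $\eps_j>0$ are small and decrease fast enough, then
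\[
U(z)=1+\sum_j\eps_j\chi_j(z)
\]
is smooth and as close to $1$ in $C^\infty$ as we wish. Set
\[
g=(1-U''/U)(dx^2+dz^2)+dy^2+|d\xi|^2,\qquad\varphi=U(z)\cos x-\cos y.
\]
Since $(\partial_x^2+\partial_z^2)(U\cos x)=-(1-U''/U)\,U\cos x$, we have $\Delta_g\varphi=-\varphi$.

\textbf{\textit{The curvature.}}
Over the middle third of $I_j$ the metric is flat, and $Z$ is a cylinder over the curve $(1+\eps_j)\cos x=\cos y$. As $\eps\to0$,
\[
\eps^{-1}\bigl((1+\eps)\cos(\sqrt\eps\,x)-\cos(\sqrt\eps\,y)\bigr)\longrightarrow1-\tfrac12x^2+\tfrac12y^2\quad\text{in }C^2_{\rm loc}.
\]
So the curve contains a regular arc of length at least $c\sqrt{\eps_j}$ on which the curvature is at least $c/\sqrt{\eps_j}$. The cylinder over this arc contributes at least
\[
c\,2^{-j}\sqrt{\eps_j}\,\Theta(c/\sqrt{\eps_j})
\]
to the integral. This exceeds one when $\eps_j$ is small enough, and the integral then diverges.

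\textbf{\textit{The topology.}}
The set $Z$ projects onto $Y=\{(x,z)\in\mathbb T^2:|U\cos x|\le1\}$. The projection has the continuous section $y=\arccos(U\cos x)$, $\xi=0$. So $H_1(Y;\mathbb Q)$ injects into $H_1(Z;\mathbb Q)$.

The boundary $\gamma_j$ of the rectangle $[-\pi/2,\pi/2]\times\overline{I_j}$ lies in $Y$, while its center $p_j$ does not. For every $k$, the loops $\gamma_1,\dots,\gamma_k$ are independent in $H_1(\mathbb T^2\setminus\{p_1,\dots,p_{k+1}\};\mathbb Q)$. They are therefore independent in $H_1(Y;\mathbb Q)$.
\end{proof}

\section{The vanishing order and the regularity of the coefficients}

\begin{proof}[Proof of the last assertion of Theorem~\ref{thm:quadratic}]
Let $m\ge2$ and $k=\lfloor m/2\rfloor$. The nodal set of the spherical harmonic $P_m^k(\cos\vartheta)\cos k\phi$ on $\mathbb S^2$ consists of $m-k$ parallels and $2k$ meridians. These cross at $2k(m-k)$ nondegenerate saddle points.

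Add $\eps$ times a spherical harmonic of degree $m$ that vanishes at none of these points. After magnification by $\eps^{-1/2}$ at any one of them, the new nodal set converges locally smoothly to a hyperbola as $\eps\to0$. For small $\eps$, its geodesic curvature therefore satisfies $\int|k_g|\ge cm^2$.

The nodal cone of the corresponding harmonic polynomial on $\R^3$ has $|\II|=|k_g|/|x|$. Hence $\mu(B_r)=r\int|k_g|\ge cm^2r$. For $n>3$, take the product with $\R^{n-3}$.
\end{proof}

\begin{proposition}\label{prop:continuous}
For every $n\ge2$, there is a uniformly elliptic equation $a_{ij}\partial_{ij}u=0$ with continuous coefficients and a $C^2$ solution satisfying \eqref{eq:doubling} for some $N$, such that $\mu(B_r)=\infty$ for all $r>0$.
\end{proposition}

\begin{proof}
By adding dummy variables, it suffices to treat $n=2$. Let $W(x,y)=x\psi(x)\chi(y)$, where $\psi\in C_c^\infty(1,2)$ is not identically zero and $\chi\in C_c^\infty(-1,1)$ equals one near $0$. With $r_j=4^{-j}$ and $j_0$ large, put
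\[
u(x,y)=xy-\sum_{j\ge j_0}j^{-1}r_j^2\,W(x/r_j,y/r_j).
\]
The summands have disjoint supports, and their $C^2$ norms are $O(1/j)$. Thus $u\in C^2$, and $D^2u$ is uniformly close to $D^2(xy)$. The function $a_{12}=-\Delta u/(2u_{xy})$ is continuous and small, and
\[
u_{xx}+2a_{12}u_{xy}+u_{yy}=0.
\]
By Taylor's formula, $\sup_{B_r(p)}|u|$ is comparable to $|u(p)|+r|\nabla u(p)|+r^2$. This gives \eqref{eq:doubling}.

Finally, $Z^*$ contains the arcs $y=j^{-1}r_j\psi(x/r_j)$, $r_j<x<2r_j$. The $j$th arc has total curvature at least $c/j$, and the sum of these numbers diverges.
\end{proof}

\end{document}
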